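\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Coind}{\mathrm{Coind}}
\newcommand{\thick}{\mathrm{thick}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\TMF}{\mathrm{TMF}}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorema}{Theorem A}
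\newtheorem*{theoremb}{Theorem B}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{construction}[equation]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{Realising representations over Morava $E$-theory\\ by permutation modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mathew asked when the perfect modules over a ring spectrum $R$ with an action of a finite group $G$ are generated, as a thick subcategory, by the permutation modules $R[G/H]$. We show that this holds for Morava $E$-theory at every height and prime and for every finite group. More generally, it holds for every even, weakly periodic $\E_\infty$-ring with regular noetherian $\pi_0$ whose formal group has finite heights, and by descent for $\KO$, the higher real $K$-theories, and $\TMF$. The proof shows that a potential counterexample is detected by a multiplicative norm, through a flat base change formula, and that the norm of such an object would carry a root of unity of impossible order. As a consequence we classify the thick tensor ideals of perfect representations over Morava $E$-theory.
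\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Permutation modules are the representations that can be written down over any base, and their maps are governed by the cohomology of classifying spaces. This article concerns the following realisation problem.

\begin{center}\emph{Given an $\E_\infty$-ring $R$ and a finite group $G$, can every perfect $R$-module with $G$-action be built from the modules $R[G/H]$ by finitely many shifts, cofibres, and retracts?}\end{center}

If so, we say that \emph{permutation modules generate} for $R$ and $G$.

\begin{example}
Let $R$ be a field of characteristic $p$ and $G$ a $p$-group. The Postnikov tower reduces the question to finite-dimensional representations, and these are iterated extensions of the trivial one. Hence permutation modules generate.
\end{example}

Some hypothesis on $R$ is needed. Take $R=\F_2[\epsilon]/(\epsilon^2)$, and let $X$ be the free module of rank one on which $C_2$ acts through $1+\epsilon$. Then $X^{tC_2}=0$, although $X\otimes_R X\simeq R$. The K\"unneth formula of Example~\ref{ex:tate} shows that no object built from permutation modules behaves in this way.

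The problem was posed by Mathew, in an appendix to Treumann's study of representations over $K$-theory. He answered it in two cases.

\begin{theorem}[{Mathew \cite[Appendix A]{Tre}}]\label{thm:mathew}
Permutation modules generate for all finite groups if $R$ is a discrete regular noetherian ring of finite Krull dimension, or if $R$ is $p$-adic complex $K$-theory.
\end{theorem}

The discrete case has since been developed much further; see Balmer--Gallauer \cite{BG} and G\'omez--Pol \cite{GP}. Over a periodic ring there is no Postnikov tower to work with. Nor can one expect to lift an algebraic filtration of $\pi_\ast X$, as there are modules over $\Z_2[(\Z/2)^3]$ which cannot be realised over $K$-theory at all \cite{Tre}. To our knowledge, the problem has remained open for Morava $E$-theory at every height $n\geq 2$. The tensor triangular geometry computed by Barthel--Castellana--Heard--Naumann--Pol \cite{BCHNP}, for instance, is that of the subcategory generated by permutation modules. We solve the problem for the following class of rings.

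\begin{mydef}\label{def:regular}
An $\E_\infty$-ring $R$ is \emph{regular} if $\pi_\ast R$ is concentrated in even degrees, the product $\pi_2R\otimes_{\pi_0R}\pi_{-2}R\to\pi_0R$ is an isomorphism, and $\pi_0R$ is a regular noetherian ring. It has \emph{finite height} if its formal group has finite height at each maximal ideal of $\pi_0R$ of positive residue characteristic.
\end{mydef}

Write $\Rep(G,R)=\Fun(BG,\Perf(R))$. Our main result is proved in Section~\ref{sec:main}.

\begin{theorema}
Let $R$ be a regular $\E_\infty$-ring of finite height and $G$ a finite group. Then $\Rep(G,R)$ is generated as a thick subcategory by the modules $R[G/A]$, where $A$ runs over the abelian subgroups of $G$ of prime power order.
\end{theorema}

Two steps of the proof parallel an idea in Davies' work on global ring spectra \cite[Sections 3--4]{Dav}. A module whose homotopy groups are projective, or have a short projective resolution, can be assembled from free modules. Its equivariant homotopy groups are then controlled by a base change map $\Lambda$, which one shows to be an isomorphism cell by cell. Our steps have a torus in the role of the trivial group, and a multiplicative norm in the role of inflation; see Propositions~\ref{prop:torus} and~\ref{prop:lambda}.

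The torus leaves one difficulty. After inverting $p$ and the Euler classes, a representation of an abelian $p$-group $A$ might have a summand on which $A$ acts through a nontrivial character $\psi$. Such a summand is invisible to homotopy fixed points. The base change formula shows that it survives the norm to some group $B$ in which every element of $A$ is a $p$th power. The norm then produces an extension of $\psi$ to $B$ of the same order as $\psi$, which cannot exist. This is reminiscent of the obstruction to adjoining roots of unity to $\E_\infty$-rings; see \cite{SVW} and \cite[Section 8]{Dav}.

The following consequences are collected in Section~\ref{sec:examples}.

\begin{theoremb}
Let $G$ be a finite group and $E$ a Morava $E$-theory of height $n\geq1$ over a perfect field of characteristic $p$.
\begin{enumerate}
\item The modules $E[G/A]$, for abelian $p$-subgroups $A$ of rank at most $n$, generate $\Rep(G,E)$; see Example~\ref{ex:E}.
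\item The $\infty$-category $\Rep(G,E)$ is equivalent to that of compact modules over Borel-equivariant $E$-theory in genuine $G$-spectra. Its thick tensor ideals correspond bijectively to the specialisation closed subsets of $\Spec\,E^0(BG)$; see Example~\ref{ex:genuine}.
\item The Tate construction is symmetric monoidal on $\Rep(C_p,E)$, and it vanishes exactly on the perfect $E[C_p]$-modules; see Example~\ref{ex:tate}.
\item Permutation modules generate for $G$ over $\KU$, $\KO$, the higher real $K$-theories, and $\TMF$; see Examples~\ref{ex:galois} and~\ref{ex:tmf}.
\end{enumerate}
\end{theoremb}

\subsection*{Outline}
Section~\ref{sec:background} recalls Euler classes and norms, and Section~\ref{sec:tori} treats tori. We claim no novelty for these, nor for the reduction to abelian groups; compare \cite[Appendix A]{Tre} and \cite{MNN}. The new work is in Section~\ref{sec:flat}, where norms are shown to be faithfully flat and to detect objects, and in Section~\ref{sec:weights}, where nontrivial characters are excluded. The first of these rests on the relation between power operations and isogenies due to Ando and Ando--Hopkins--Strickland \cite{AHS}, although we prove what we need directly. Theorem~A is deduced in Section~\ref{sec:main}, and Section~\ref{sec:examples} contains the examples. Theorem~\ref{thm:mathew} is not used.

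\subsection*{Conventions}
\subsubsection*{Algebraic}
Groups are written multiplicatively. The character group of a compact abelian Lie group $G$ is $\widehat G$, and $G^p\leq G$ is the subgroup of $p$th powers. We write $R_0=\pi_0R$.

\subsubsection*{Categorical}
We work with stable $\infty$-categories. The mapping spectrum is $\hom(X,Y)$, and $\End(X)=\pi_0\hom(X,X)$. We write $\thick(X)$ for the thick subcategory generated by $X$, and $X/f$ for the cofibre of a graded endomorphism $f$. We often use the following standard fact: if $\varphi$ is a graded natural endomorphism of the identity of the homotopy category which commutes with suspension, then the objects on which $\varphi$ is nilpotent form a thick subcategory, and each such $X$ lies in $\thick(X/\varphi)$.

\subsubsection*{Homotopical}
Group actions are Borel actions, and tensor products of modules are over $R$. In Sections~\ref{sec:background}--\ref{sec:main} the ring $R$ is regular, and we fix a complex orientation. No compatibility with the $\E_\infty$-structure is required.

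\section{Background on representations over ring spectra}\label{sec:background}

For a compact Lie group $G$, put $\Rep(G)=\Rep(G,R)$. This is symmetric monoidal with unit $\one$, every object $X$ has a dual $X^\vee$, and $\hom(X,Y)=(X^\vee\otimes Y)^{hG}$. Equivalences are detected on underlying modules. For a closed subgroup $H$, the right adjoint $\Coind_H^G$ to restriction preserves perfect modules, as $G/H$ is a finite complex. It agrees with $\Ind_H^G$ when $H$ has finite index.

A character $\chi$ of $G$ has an Euler class $e(\chi)\in\pi_{-2}R^{hG}$. It is the composite of $\one\to R\otimes S^\chi$ with the Thom equivalence $R\otimes S^\chi\simeq\Sigma^2\one$, and $\one/e(\chi)$ is the object $R^{S(\chi)}$ of cochains on the unit circle of $\chi$. Hence, if $(\theta_1,\dots,\theta_r)\colon G\to(S^1)^r$ is surjective with kernel $H$, then
\begin{equation}\label{eq:koszul}
X^{hH}\simeq X^{hG}/(e(\theta_1),\dots,e(\theta_r)).
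\end{equation}
For a finite abelian group $A$ we set $e_A=\prod_{\chi\neq1}e(\chi)$. An object induced from a proper subgroup is annihilated by $e_A$, since some nontrivial character restricts trivially to that subgroup. Conversely, for $\chi\neq1$ the circle $S(\chi)$ is built from cells $A/\ker\chi$. So $X/e_A$ lies in the thick subcategory generated by objects induced from proper subgroups.

\begin{construction}\label{con:action}
Let $A$ be finite abelian and $\mu\colon BA\times BA\to BA$ the multiplication. For $X\in\Rep(A)$, regard $\mu^\ast X$ as a functor $BA\to\Rep(A)$ with value $X$. This gives a homomorphism $a\mapsto a_X$ from $A$ to the units of $\End(X)$. Since $\mu^\ast$ is exact and symmetric monoidal, $a_X$ is natural in $X$, commutes with suspension, and satisfies $a_{X\otimes Y}=a_X\otimes a_Y$ and $a_\one=1$. We usually write $a$ for $a_X$.
\end{construction}

\begin{construction}
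Let $G$ be a compact abelian Lie group and $H$ a closed subgroup with finite quotient $Q\neq1$. Taking tensor products over the fibres of the finite covering $BH\to BG$ defines the \emph{norm}
\[N=N_H^G\colon\Rep(H)\longrightarrow\Rep(G).\]
It is symmetric monoidal and commutes with base change of coverings; see \cite{BH}. Call an object of $\Rep(G)$ \emph{$Q$-induced} if it is a finite sum of objects induced from proper subgroups containing $H$. Such objects are annihilated by $e_Q$.
\end{construction}

The next lemma is the Borel form of familiar properties of norms; compare \cite{HHR} and \cite[Section III.1]{NS}.

\begin{lemma}\label{lem:norm}
In the situation above, the following hold.
\begin{enumerate}
\item For a cofibre sequence $X\to Y\to Z$, the object $NY$ has a finite filtration with first stage $NX\to NY$ and last quotient $NY\to NZ$, whose other quotients are $Q$-induced.
\item For parallel maps $f$ and $g$, the map $N(f+g)-Nf-Ng$ factors through a $Q$-induced object.
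\item If a closed subgroup $K\leq G$ surjects onto $Q$, then $\Res_K N_H^G\simeq N_{H\cap K}^K\Res_{H\cap K}$.
\item If $G$ is finite and $a\in H$, then $N(a_X)=a_{NX}$.
\item Suppose a unit of $\pi_2R$ is used to move Euler classes to degree zero. Then $N(e(\chi))$ is a unit multiple of the product of the $e(\theta)$, taken over the characters $\theta$ of $G$ extending $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $X\to Y$ as a filtered object and take its norm in filtered objects. Passing to the associated graded is symmetric monoidal, so the graded object is
\[N(X\oplus Z)=\bigoplus_{U\subseteq Q}Z^{\otimes U}\otimes X^{\otimes(Q\setminus U)},\]
graded by $|U|$. Every subset other than $\varnothing$ and $Q$ has a proper stabiliser in $Q$. This proves (1). Part (2) follows from the same decomposition, by writing $f+g$ as the composite of the diagonal, $f\oplus g$, and the fold map.

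Part (3) is base change along $BK\to BG$. Part (4) is base change along the multiplication $BH\times BG\to BG$, which pulls $BH\to BG$ back to $BH\times BH\to BH\times BG$.

For (5), the norm of $\one\to R\otimes S^\chi$ is $\one\to R\otimes S^{\Ind\chi}$, and $\Ind\chi$ is the sum of the extensions of $\chi$. The norm of the chosen equivalence $R\otimes S^\chi\simeq\one$ is an equivalence $R\otimes S^{\Ind\chi}\simeq\one$. Any two such equivalences differ by a unit.
\end{proof}

\section{Realising representations of tori}\label{sec:tori}

Let $T=(S^1)^r$, and let $u_1,\dots,u_r$ be the Euler classes of the projections. The ring $\pi_\ast R^{hT}$ is even and weakly periodic, and $S=\pi_0R^{hT}$ is the completed symmetric algebra of a projective $R_0$-module of rank $r$. In particular, $S$ is regular noetherian. Its maximal ideals are generated by the augmentation ideal together with a maximal ideal of $R_0$.

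\begin{prop}\label{prop:torus}
We have $\Rep(T)=\thick(\one)$. Moreover, $\pi_\ast Z^{hT}$ is finitely generated over $\pi_\ast R^{hT}$ for every $Z\in\Rep(T)$.
\end{prop}

\begin{proof}
Put $M_j=Z^{hT}/(u_1,\dots,u_j)$, so that $M_r\simeq Z$ by (\ref{eq:koszul}). In particular, $(-)^{hT}$ detects equivalences. The module $Z^{hT}$ is the limit of the sections of $Z$ over the spaces $(\mathbb{CP}^m)^r$, on each of which the $u_i$ are nilpotent. Thus every $\pi_\ast M_j$ is derived complete with respect to each $u_i$.

Suppose $\pi_\ast M_j$ is finitely generated. Then so is its submodule $(\pi_\ast M_{j-1})/u_j$. Lift generators to obtain a map from a finite free module to $\pi_\ast M_{j-1}$. Its cokernel is derived $u_j$-complete and $u_j$-divisible, and so vanishes. By descending induction, $\pi_\ast M_0$ is finitely generated.

By regularity, $\pi_\ast M_0$ has finite projective dimension. Choose a map from a finite free $R^{hT}$-module to $M_0$ which is surjective on homotopy. If $\pi_\ast M_0$ is projective, then $M_0$ is a retract of this free module, as in \cite[Section 4]{Dav}. Otherwise the homotopy of the fibre is finitely generated of smaller projective dimension. By induction, $M_0$ is perfect.

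Finally, $(-)^{hT}$ identifies $\thick(\one)$ with $\Perf(R^{hT})$, and it is fully faithful on maps out of objects of $\thick(\one)$. So there is a map $Z'\to Z$ with $Z'\in\thick(\one)$ which is an equivalence on homotopy fixed points. It is therefore an equivalence.
\end{proof}

Let $A$ be a finite abelian group. We always embed $A$ in a torus $T$ by writing it as a product of $r$ cyclic groups and placing each in a circle.

\begin{lemma}\label{lem:koszul}
There are elements $a_1,\dots,a_r\in A$ such that, for each $X\in\Rep(A)$, there are fibre sequences
\[X_j\longrightarrow X_{j-1}\xrightarrow{\ a_j-1\ }X_{j-1},\qquad 1\leq j\leq r,\]
with $X_0=X$ and $X_r\simeq\Res_A\Coind_A^TX$. In particular, $X_r$ lies in both $\thick(X)$ and $\thick(\one)$.
\end{lemma}

\begin{proof}
Let $\partial\colon T/A\to BA$ be the fibre of $BA\to BT$, and let $a_j$ be the image of the $j$th circle of the torus $T/A$. The pullback $BA\times_{BT}BA$ is $T/A\times BA$, with the two projections given by $\mathrm{pr}_2$ and $\mu\circ(\partial\times\mathrm{id})$. By base change, $\Res_A\Coind_A^TX$ is the limit of
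\[T/A\xrightarrow{\ \partial\ }BA\xrightarrow{\ \mu^\ast X\ }\Rep(A).\]
Compute this limit one circle at a time. The limit over a circle is the fibre of the monodromy minus the identity. Since $\mu^\ast$ commutes with finite limits, the monodromy of the $j$th circle on $X_{j-1}$ is $(a_j)_{X_{j-1}}$. The last claim follows from Proposition~\ref{prop:torus}.
\end{proof}

\section{Faithfully flat norms}\label{sec:flat}

In this section and the next, $R_0$ is a complete regular local ring with maximal ideal $\m$ and residue characteristic $p$, and the formal group over $R_0/\m$ has finite height $n$. We assume $p\neq0$ in $R_0$, so that $R_0$ is torsion-free. Using a unit of $\pi_2R$, we place all Euler classes in degree zero.

Let $F$ be the resulting formal group law. By Weierstrass preparation, $[p](x)$ is a unit multiple of a monic polynomial $g(x)$ of degree $p^n$. The polynomial $g$ is separable over $R_0[1/p]$, as a finite flat group scheme of invertible order is \'etale. Fix
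\[Q=(C_p)^n,\qquad G=T\times Q.\]
By \cite[Section 5]{HKR}, the rings $R^{hQ}$ and $R^{hG}$ are even, with
\[\pi_0R^{hQ}=R_0[x_1,\dots,x_n]/(g(x_1),\dots,g(x_n)),\qquad \pi_0R^{hG}=(\pi_0R^{hQ})[[u_1,\dots,u_r]].\]
Here $x_i$ is the Euler class of the $i$th basic character of $Q$. Both rings are complete local. As $e(\theta\theta')=e(\theta)+_Fe(\theta')$, the difference $e(\theta)-e(\theta')$ is a unit multiple of $e(\theta/\theta')$. Likewise, the characters whose Euler class lies in a given ideal form a subgroup.

\begin{construction}[Drinfeld \cite{Dri}]\label{con:D}
We construct a quotient $D$ of $\pi_0R^{hQ}$ which is nonzero, finite free over $R_0$, and satisfies
\[D[1/p]=(\pi_0R^{hQ})[(pe_Q)^{-1}].\]
Start with $D_0=R_0$. For $j<n$, suppose we have a finite free quotient $D_j$ of $\pi_0R^{h(C_p)^j}$ such that $D_j[1/p]$ is the localisation at $p$ and the Euler classes of the nontrivial characters. The $p^j$ classes $e(\tau)$, for $\tau$ a character of $(C_p)^j$, are roots of $g$ whose differences are invertible in $D_j[1/p]$. As $D_j$ is torsion-free, we can write $g(x)=g_j(x)\prod_\tau(x-e(\tau))$ in $D_j[x]$.

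Set $D_{j+1}=D_j[x_{j+1}]/(g_j(x_{j+1}))$. This is free of rank $p^n-p^j>0$ over $D_j$. Since $g$ is separable away from $p$, the ring $D_{j+1}[1/p]$ is obtained from $D_j[1/p][x_{j+1}]/(g)$ by inverting all $x_{j+1}-e(\tau)$. This amounts to inverting the Euler classes of the new characters. Finally, put $D=D_n$.
\end{construction}

Write $D[[u]]=D[[u_1,\dots,u_r]]$. Applying the norm to endomorphisms of the unit gives a map
\[P\colon S=R_0[[u_1,\dots,u_r]]\xrightarrow{\ N_T^G\ }\pi_0R^{hG}\longrightarrow D[[u]].\]

\begin{prop}\label{prop:flat}
The map $P$ is a faithfully flat ring homomorphism.
\end{prop}

\begin{proof}
The map is multiplicative and unital. It is additive by Lemma~\ref{lem:norm}(2), because $e_Q$ is not a zero divisor in $D[[u]]$. By base change, $P$ is natural in $T$, so that $P(R_0)\subseteq D$. Restricting from $G$ to $T$ shows that
\begin{equation}\label{eq:frob}
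P(f)\equiv f^{p^n}\pmod{(x_1,\dots,x_n)}.
\end{equation}
In particular, $P$ is a local homomorphism.

We claim that any prime $\q$ of $D$ containing $P(\m)$ is maximal. Take $T=S^1$ with Euler class $u$. Let $s\geq1$ be the number of $\tau\in\widehat Q$ with $e(\tau)\in\q$, and let $h\leq p^n$ be the order of vanishing of $[p](u)$ in $(D/\q)[[u]]$. By Lemma~\ref{lem:norm}(5), we have up to units
\[P(u)=\prod_{\tau\in\widehat Q}\bigl(u+_Fe(\tau)\bigr),\qquad P([p](u))=\prod_{\tau\in\widehat Q}\bigl([p](u)+_Fe(\tau)\bigr).\]
In $(D/\q)[[u]]$ these have orders $s$ and $sh$, respectively. On the other hand, $[p](u)$ is a unit multiple of $u^{p^n}$ modulo $\m S$. As $P(\m)\subseteq\q$, the series $P([p](u))$ is a unit multiple of $P(u)^{p^n}$ in $(D/\q)[[u]]$. Hence $h=p^n$, so $[p](u)$ is a unit multiple of $u^{p^n}$ modulo $\q$. Since $[p](x_i)=0$ in $D$, every $x_i$ lies in $\q$. Now (\ref{eq:frob}) gives $\m\subseteq\q$, which proves the claim.

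Return to a general $T$. A prime of $D[[u]]$ containing the image of the maximal ideal of $S$ contains the maximal ideal of $D$ by the claim. It then contains each $u_i$ by (\ref{eq:frob}). So the closed fibre of $P$ has dimension zero.

The ring $D[[u]]$ is finite free over $S$ through the standard inclusion, and is therefore Cohen--Macaulay of dimension $\dim S$. A local homomorphism from a regular local ring to a Cohen--Macaulay local ring of the same dimension, with zero-dimensional closed fibre, is flat \cite[Theorem 23.1]{Mats}. Being local, it is faithfully flat.
\end{proof}

Put $S'=D[[u]][1/p]=(\pi_0R^{hG})[(pe_Q)^{-1}]$, regarded as an $S$-algebra through $P$. For $Z\in\Rep(T)$, set
\[V(Z)=(N_T^GZ)^{hG}[(pe_Q)^{-1}].\]
The following plays the part of global flatness in \cite[Section 3]{Dav}.

\begin{prop}\label{prop:lambda}
For every $Z\in\Rep(T)$, the natural map
\[\Lambda_Z\colon S'\otimes_S\pi_0Z^{hT}\longrightarrow\pi_0V(Z),\qquad s\otimes z\longmapsto s\cdot N(z),\]
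is an isomorphism. In particular, $\pi_0V(Z)$ and $\pi_1V(Z)$ are finitely generated over $S'$.
\end{prop}

\begin{proof}
Here $z$ is viewed as a map $\one\to Z$. The map $\Lambda_Z$ is well defined by Lemma~\ref{lem:norm}(2) and the identity $N(fz)=N(f)N(z)$ for $f\in S$.

By Lemma~\ref{lem:norm}(1), $V$ takes cofibre sequences to cofibre sequences. So the target of $\Lambda$ is a homological functor, and $V(\Sigma Z)\simeq\Sigma V(Z)$. The source is homological by Proposition~\ref{prop:flat}. By the five lemma, the objects $Z$ such that $\Lambda_{\Sigma^jZ}$ is bijective for all $j$ form a thick subcategory. It contains $\one$: for even $j$ we have $\Sigma^j\one\simeq\one$, where $\Lambda$ is the identity of $S'$, and for odd $j$ both sides vanish. Now apply Proposition~\ref{prop:torus}.
\end{proof}

We can now show that norms detect objects. The choice of $Q$ of rank exactly $n$ is what forces the equality $B^p=A$ below.

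\begin{theorem}\label{thm:detect}
Let $A$ be a finite abelian $p$-group, and let $X\in\Rep(A)$ be an object on which $pe_A$ is not nilpotent. Then there is a finite abelian $p$-group $B\supsetneq A$ with $B^p=A$ such that $pe_B$ is not nilpotent on $N_A^BX$.
\end{theorem}

\begin{proof}
Embed $A$ in $T$ and let $Z=\Coind_A^T(X^\vee\otimes X)$, so that $\pi_0Z^{hT}=\End(X)$. This is a finitely generated $S$-module, annihilated by $e(\chi)$ whenever $\chi|_A=1$. By hypothesis it remains nonzero after inverting $pe_A$. So its support contains a prime $\p$ of $S$ with $p\notin\p$ and
\begin{equation}\label{eq:prime}
e(\chi)\in\p\iff\chi|_A=1\qquad(\chi\in\widehat T).
\end{equation}
By Proposition~\ref{prop:flat} there is a prime $\q$ of $S'$ with $P^{-1}(\q)=\p$. We also view $\q$ as a prime of $\pi_0R^{hG}$ not containing $pe_Q$. Define
\[\Gamma=\{\theta\in\widehat G\mid e(\theta)\in\q\},\qquad B=\bigcap_{\theta\in\Gamma}\ker\theta\leq G.\]

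We first identify $B$. Since $e_Q\notin\q$, we have $\Gamma\cap\widehat Q=1$, so $B$ surjects onto $Q$. By Lemma~\ref{lem:norm}(5), a character $\chi$ of $T$ extends to an element of $\Gamma$ if and only if $P(e(\chi))\in\q$. By (\ref{eq:prime}), this means that $\chi|_A=1$. Hence $B\cap T=A$, and $\Gamma\cong\widehat{T/A}$ is free abelian of rank $r$. Thus $B$ is a finite abelian $p$-group with $B/A\cong Q$.

If $\theta^p\in\Gamma$, then $e(\theta)$ is a root of $g$ in the residue field of $\q$. Characters which differ in $\widehat B=\widehat G/\Gamma$ give different roots. So $\widehat B$ has at most $p^n$ elements of order dividing $p$, that is, $[B:B^p]\leq p^n$. But $B^p\subseteq A$ and $[B:A]=p^n$. We conclude that $B^p=A$.

Next, Proposition~\ref{prop:lambda} shows that $V(Z)_\q$ has finitely generated homotopy over the local ring $S'_\q$. This homotopy is nonzero, as $S_\p\to S'_\q$ is faithfully flat and $\p$ is in the support of $\End(X)$. Choose a basis $\theta_1,\dots,\theta_r$ of $\Gamma$. By (\ref{eq:koszul}) and Nakayama's lemma,
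\[\bigl((N_T^GZ)^{hB}\bigr)_\q\simeq V(Z)_\q/(e(\theta_1),\dots,e(\theta_r))\neq0.\]
The class $pe_B$ is the restriction of $p$ times a product of Euler classes of characters outside $\Gamma$, and this product is not in $\q$. Therefore $pe_B$ is not nilpotent on
\[\Res_BN_T^GZ\simeq N_A^B\Res_AZ,\]
where we have used Lemma~\ref{lem:norm}(3).

Finally, consider the objects $Y\in\Rep(A)$ for which $pe_B$ is nilpotent on $N_A^BY$. They form a thick tensor ideal, by Lemma~\ref{lem:norm}(1) and monoidality. If $X$ belonged to this ideal, then so would $\Res_AZ\in\thick(X^\vee\otimes X)$; see Lemma~\ref{lem:koszul}. We have just excluded this.
\end{proof}

\section{Weights of representations}\label{sec:weights}

We keep the hypotheses of Section~\ref{sec:flat}, and let $A$ be a finite abelian $p$-group.

\begin{mydef}
Consider the category with the objects of $\Rep(A)$ and the morphism groups
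\[\bigl(\pi_0\hom(X,Y)\bigr)[e_A^{-1}]\otimes_\Z\C.\]
Let $\D(A)$ be its idempotent completion. An object $W$ of $\D(A)$ has \emph{weight} $\psi\in\widehat A$ if $a_W=\psi(a)$ for all $a\in A$.
\end{mydef}

We use $\D(A)$ only as a $\C$-linear additive symmetric monoidal category, in which every object is dualisable. For $W\in\D(A)$, the functor $\Hom_{\D(A)}(W,-)$ is homological on $\Rep(A)$, since localisation and $-\otimes_\Z\C$ are exact. As $R_0$ is a $\Z_{(p)}$-algebra, a morphism of $\Rep(A)$ vanishes in $\D(A)$ if and only if it is annihilated by a power of $pe_A$.

The idempotents of $\C[A]$ split every object as $W=\bigoplus_\psi W_\psi$, with $W_\psi$ of weight $\psi$. Weights multiply under tensor products. Since $a$ acts semisimply, an object $X\in\Rep(A)$ has weight $1$ in $\D(A)$ if and only if $pe_A(a-1)$ is nilpotent on $X$ for all $a\in A$. Hence these objects form a thick subcategory of $\Rep(A)$. It contains $\one$ and every object induced from a proper subgroup.

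\begin{lemma}\label{lem:weightone}
Every object of weight $1$ in $\D(A)$ is a retract of the image of an object of $\thick(\one)\subseteq\Rep(A)$.
\end{lemma}

\begin{proof}
Let $W$ have weight $1$, and choose a split monomorphism $W\to X$ with $X\in\Rep(A)$. Use the notation of Lemma~\ref{lem:koszul}. By naturality, every map $W\to X_{j-1}$ is annihilated by $a_j-1$, and so lifts to $X_j$. Thus $W\to X$ lifts to $X_r\in\thick(\one)$, and the lift is again a split monomorphism.
\end{proof}

\begin{prop}\label{prop:normweight}
Let $B\supsetneq A$ be a finite abelian $p$-group. The norm induces a $\C$-linear symmetric monoidal functor $N\colon\D(A)\to\D(B)$ with the following properties.
\begin{enumerate}
\item If $W$ has weight $\psi$, then every weight occurring in $NW$ restricts to $\psi$ on $A$.
\item If $W$ has weight $1$, then so does $NW$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:norm}(2), the norm is an additive functor from the homotopy category of $\Rep(A)$ to $\D(B)$. It inverts $e_A$ by Lemma~\ref{lem:norm}(5), because extensions of nontrivial characters are nontrivial. So it passes to the localisation. We then extend it $\C$-linearly and to the idempotent completion.

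Part (1) follows from Lemma~\ref{lem:norm}(4), since $a_{NW}=N(a_W)=\psi(a)$ for $a\in A$.

For (2), Lemma~\ref{lem:norm}(1) shows that the objects $Y\in\Rep(A)$ for which $NY$ has weight $1$ form a thick subcategory. It contains $\one$, as $N\one\simeq\one$. Now use Lemma~\ref{lem:weightone}.
\end{proof}

\begin{theorem}\label{thm:weights}
Every object of $\D(A)$ has weight $1$.
\end{theorem}

\begin{proof}
Suppose some $X'\in\Rep(A)$ has a nonzero summand of nontrivial weight in $\D(A)$. Let $X\in\Rep(A)$ be the cofibre of $\sum_{a\in A}a\colon X'\to X'$. This sum is invertible on weight $1$ and zero on all other weights. The long exact sequences for $\Hom_{\D(A)}(W,-)$ then show that $X$ is nonzero in $\D(A)$ and has no summand of weight $1$.

By Theorem~\ref{thm:detect}, there is a group $B$ with $B^p=A$ such that $NX\neq0$ in $\D(B)$. As $N$ is additive, $N(X_\psi)\neq0$ for some $\psi\neq1$. Choose a nonzero summand $W$ of $N(X_\psi)$ of some weight $\phi\in\widehat B$. By Proposition~\ref{prop:normweight}(1), $\phi$ extends $\psi$.

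Let $q>1$ be the order of $\psi$, a power of $p$. The object $X_\psi^{\otimes q}$ has weight $1$. By Proposition~\ref{prop:normweight}(2), so does $N(X_\psi^{\otimes q})\cong N(X_\psi)^{\otimes q}$, and hence so does its summand $W^{\otimes q}$. This summand is nonzero. Indeed, a dualisable object $U$ is a retract of $U\otimes U^\vee\otimes U$, so $U\otimes U=0$ forces $U=0$, and one iterates. As $W^{\otimes q}$ has weight $\phi^q$, we obtain $\phi^q=1$.

Each $a\in A$ has the form $b^p$ with $b\in B$, and therefore
\[\psi(a)^{q/p}=\phi(b)^q=1.\]
This contradicts the choice of $q$.
\end{proof}

\begin{cor}\label{cor:local}
For all $X\in\Rep(A)$ and $a\in A$, the endomorphism $e_A(a-1)$ of $X$ is nilpotent. This also holds if $p=0$ in $R_0$.
\end{cor}

\begin{proof}
We have $(pe_A)^m(a-1)=0$ on $X$ for some $m\geq1$. This is Theorem~\ref{thm:weights} if $p\neq0$, and it is trivial if $p=0$. Since $(a-1)^{|A|}$ is divisible by $p$ in $\Z[A]$, it follows that $e_A^m(a-1)^{m|A|+1}=0$.
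\end{proof}

\section{Realising representations by permutation modules}\label{sec:main}

Now let $R$ be any regular $\E_\infty$-ring of finite height. We first remove the assumption that $R_0$ is complete and local.

\begin{prop}\label{prop:nilpotent}
Let $A$ be a finite abelian $p$-group, $a\in A$, and $X\in\Rep(A)$. Then $\varphi=e_A(a-1)$ is nilpotent in the graded ring $M=\pi_\ast\hom(X,X)$.
\end{prop}

\begin{proof}
We may assume $A\neq1$. Embed $A$ in $T$. Then $M=\pi_\ast Z^{hT}$ for $Z=\Coind_A^T(X^\vee\otimes X)$. The annihilators in $S$ of the powers of $\varphi$ form an increasing chain of ideals. So it suffices to show that $\varphi$ is nilpotent in $M_\n$ for every maximal ideal $\n$ of $S$.

Let $\m$ be the corresponding maximal ideal of $R_0$, and let $R'$ be the completion of $R$ at $\m$. This is a regular $\E_\infty$-ring of finite height, and $\pi_0R'$ is the $\m$-adic completion of $R_0$. Moreover, $\pi_0(R')^{hT}$ is the completion $S^\wedge_\n$, which is faithfully flat over $S_\n$. The natural map
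\[Z^{hT}\otimes_{R^{hT}}(R')^{hT}\longrightarrow(Z\otimes R')^{hT}\]
is an equivalence for $Z=\one$, and hence for all $Z$ by Proposition~\ref{prop:torus}. Thus $M\otimes_SS^\wedge_\n$ is the graded endomorphism ring of $X\otimes R'$ in $\Rep(A,R')$, and $M_\n$ injects into it.

If $R_0/\m$ has characteristic $p$, then $\varphi$ is nilpotent in this ring by Corollary~\ref{cor:local}. Otherwise $p$ is invertible in $R'$. Then restriction $(R')^{hA}\to R'$ is an equivalence, so $e_A=0$ over $R'$.
\end{proof}

\begin{proof}[Proof of Theorem A]
First let $G=A$ be an abelian $p$-group. We use induction on $|A|$, the trivial group being clear. Let $\mathcal{J}\subseteq\Rep(A)$ be the thick subcategory generated by the objects induced from proper subgroups. By induction, $\mathcal{J}$ is generated by permutation modules.

In the Verdier quotient $\Rep(A)/\mathcal{J}$, the class $e_A$ acts invertibly, since $X/e_A\in\mathcal{J}$ for all $X$. By Proposition~\ref{prop:nilpotent}, each $a-1$ is then nilpotent on every object of the quotient. In the notation of Lemma~\ref{lem:koszul}, it follows that $X_{j-1}\in\thick(X_j)$ in the quotient for each $j$. Hence $X\in\thick(X_r)\subseteq\thick(\one)$ there. So $\Rep(A)$ is generated by $\mathcal{J}$ and $\one=R[A/A]$.

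Next let $G$ be any $p$-group. Choose a faithful unitary representation of $G$, and let $\mathrm{Fl}$ be its manifold of complete flags. This is a finite $G$-CW complex with abelian stabilisers. By the projective bundle theorem, suitable monomials in the Euler classes of the tautological line bundles give an equivalence in $\Rep(G)$ from a finite sum of shifts of $\one$ to $R^{\mathrm{Fl}}$. One of these monomials is $1$. So $X$ is a retract of $X\otimes R^{\mathrm{Fl}}$. The latter is built from objects $\Ind_A^G\Res_AX$ with $A$ abelian, to which the first case applies.

Finally let $G$ be any nontrivial finite group, with Sylow subgroups $G_p$. The composite $\one\to R[G/G_p]\to\one$ of the transfer and the fold map is multiplication by $[G:G_p]$ on underlying modules. These indices have no common factor. So some integral combination of the composites is the identity on underlying modules, and is thus an equivalence. Therefore $X$ is a retract of $\bigoplus_p\Ind_{G_p}^G\Res_{G_p}X$, and we are reduced to the second case.
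\end{proof}

\begin{remark}
Finite height enters only through Section~\ref{sec:flat}, where it fixes the rank of $Q$ and gives the flatness of $P$. We do not know whether Theorem~A holds for all regular $\E_\infty$-rings.
\end{remark}

\section{Examples}\label{sec:examples}

Throughout, $E$ is a Morava $E$-theory of height $n$ over a perfect field $k$ of characteristic $p$. It is regular of finite height, with $\pi_0E\cong W(k)[[v_1,\dots,v_{n-1}]]$.

We use one further standard fact, valid for any $\E_\infty$-ring $R$. In the Verdier quotient $\Rep(G,R)/\thick(R[G])$, the mapping spectra are
\begin{equation}\label{eq:tate}
\hom(X,Y)\simeq(X^\vee\otimes Y)^{tG}.
\end{equation}
This follows from the formula for mapping spectra in a Verdier quotient \cite[Theorem I.3.3]{NS}, on tensoring $Y$ with the finite skeleta of $EG$.

\begin{example}[Morava $E$-theory]\label{ex:E}
The index of a Sylow $p$-subgroup is invertible in $E$, so only abelian $p$-subgroups $A$ are needed in Theorem~A. Suppose $A$ has rank greater than $n$. At a prime of $E^0(BA)$ not containing $e_A$, the characters of order dividing $p$ would give more than $p^n$ distinct roots of $g$. So there is no such prime, and $e_A$ is nilpotent. Then $\one\in\thick(\one/e_A)$, and $\Rep(A,E)$ is generated by objects induced from proper subgroups. By induction, $\Rep(G,E)$ is generated by the $E[G/A]$ with $A$ an abelian $p$-group of rank at most $n$.
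\end{example}

\begin{example}[Genuine refinements and thick tensor ideals]\label{ex:genuine}
Let $\underline{E}$ be the Borel-complete genuine $G$-spectrum attached to $E$. The compact $\underline{E}$-modules are generated by the objects $\underline{E}\otimes G/H_+$. The mapping spectra between these are the $E$-cohomology spectra of the Borel constructions on $G/H\times G/K$, exactly as in $\Rep(G,E)$. So the symmetric monoidal forgetful functor from compact $\underline{E}$-modules to $\Rep(G,E)$ is fully faithful; compare \cite{MNN}. By Theorem~A it is an equivalence. In other words, every action on a perfect $E$-module is realised by an essentially unique compact genuine module.

It is shown in \cite{BCHNP} that the Balmer spectrum of the compact $\underline{E}$-modules is homeomorphic to the noetherian space $\Spec\,E^0(BG)$. By Balmer's classification \cite{Bal}, the thick tensor ideals of $\Rep(G,E)$ therefore correspond to the specialisation closed subsets of $\Spec\,E^0(BG)$.
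\end{example}

\begin{example}[Tate constructions]\label{ex:tate}
For any $\E_\infty$-ring $R$ and any $Y\in\Rep(C_p,R)$, the natural map
\[X^{tC_p}\otimes_{R^{tC_p}}Y^{tC_p}\longrightarrow(X\otimes Y)^{tC_p}\]
is an equivalence for $X=\one$ and for $X=R[C_p]$. It is thus an equivalence for every $X$ built from permutation modules. If $R$ is regular of finite height, then by Theorem~A this covers all $X$.

In that case $X^{tC_p}=0$ implies $(X\otimes X^\vee)^{tC_p}=0$. By (\ref{eq:tate}), this means that $X$ is a perfect $R[C_p]$-module. The converse is clear.
\end{example}

\begin{example}[Real $K$-theories]\label{ex:galois}
Let $R\to R'$ be a faithful Galois extension with finite Galois group. Then $R'$ is a perfect $R$-module \cite{Rog}, and $R\in\thick(R')$ by \cite[Theorem 3.38]{MatGal}. Suppose that permutation modules generate for $R'$ and $G$. For $X\in\Rep(G,R)$ we have $X\in\thick(X\otimes R')$. The object $X\otimes R'$ is built from the modules $R'[G/H]$, and each of these lies in $\thick(R[G/H])$. So permutation modules generate for $R$ and $G$.

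Theorem~A applies directly to $\KU$. The argument above then covers $\KO$, using the faithful Galois extension $\KO\to\KU$ of \cite{Rog}. It also covers the higher real $K$-theories $E^{hK}$, for $K$ a finite subgroup of the extended Morava stabiliser group, since $E^{hK}\to E$ is a faithful $K$-Galois extension \cite{HMS}.
\end{example}

\begin{example}[Topological modular forms]\label{ex:tmf}
For $m\geq3$, the moduli of elliptic curves with full level $m$ structure is a smooth affine curve over $\Z[1/m]$. So $\TMF(m)$ is regular, with heights at most two. The map $\TMF[1/m]\to\TMF(m)$ is a faithful $\mathrm{GL}_2(\Z/m)$-Galois extension \cite{MM}. By Example~\ref{ex:galois}, permutation modules generate over $\TMF[1/m]$.

To treat $\TMF$ itself, the last paragraph of the proof of Theorem~A lets us assume that $G$ is a $p$-group. Choose $m\in\{3,4\}$ prime to $p$. Then $p$ acts invertibly on the cofibre of $\TMF\to\TMF[1/m]$, so inverting $m$ does not change Tate constructions for $G$. By (\ref{eq:tate}), base change induces a fully faithful functor
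\[\Rep(G,\TMF)/\thick(\TMF[G])\longrightarrow\Rep(G,\TMF[1/m])/\thick(\TMF[1/m][G]).\]
The images of the permutation modules generate the target. By full faithfulness they generate the source, and hence they generate $\Rep(G,\TMF)$.
\end{example}

\end{document}
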